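\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\bdy}{\partial}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\setminus}{\smallsetminus}

\title{Volumes of semi-adequate links and the Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the volume of every hyperbolic semi-adequate link is at least a universal constant times the absolute value of the second coefficient of its Jones polynomial, read from the adequate end. This extends the lower bound in the volumish theorem of Dasbach and Lin beyond alternating links. At the cost of a worse constant, it removes the correction term from the estimate of Futer, Kalfagianni, and Purcell. The proof applies combinatorial area to Murasugi sums of checkerboard surfaces. For adequate links we also give an upper bound, so that for adequate knots of bounded Turaev genus, two coefficients of the Jones polynomial coarsely determine the volume.
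\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

In 2004, Lackenby showed that the volume of a hyperbolic alternating link agrees, up to universal factors, with the twist number of a suitably reduced alternating diagram \cite{lac04}. Dasbach and Lin then found this twist number in the Jones polynomial: it is the sum of the absolute values of the second and penultimate coefficients \cite{dl07}. The resulting estimate on volume is known as the volumish theorem.

The natural setting for these coefficients is the much larger class of semi-adequate links, which includes all alternating links, positive links, Montesinos links, and closed 3-braids \cite{lt88, sto11}. If $L$ is $A$-adequate, then the absolute value $\beta_A(L)$ of one of the two coefficients is the first Betti number of a graph associated with the diagram, and the same number appears in all the coloured Jones polynomials \cite{dl06, sto11}. Futer, Kalfagianni, and Purcell related it to geometry by computing the guts of a state surface and applying a theorem of Agol, Storm, and Thurston \cite{ast07}. For a prime $A$-adequate diagram of a hyperbolic link, they proved
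\begin{equation}\label{Eqn:FKP}
\vol(S^3\setminus L)\geq v_8\bigl(\beta_A(L)-1-\|E_c\|\bigr),
\end{equation}
where $v_8$ is the volume of a regular ideal octahedron \cite[Chapters~5 and~9]{fkp13}.

The term $\|E_c\|$ counts certain product disks, and it threatens to cancel the main term. Lower bounds in terms of the Jones polynomial have been obtained under further hypotheses. These cover diagrams with at least seven crossings in each twist region \cite{fkp08}, certain Conway sums \cite{fkp09}, diagrams whose two-edge loops lie in twist regions \cite{fkp13, gia15}, and Montesinos links \cite{fkp13, fp16}. In general, however, it has remained open whether $\beta_A(L)$ alone bounds the volume from below; see \cite[Chapter~10]{fkp13} for the problem of eliminating $\|E_c\|$. To our knowledge it was not even known that $\beta_A$ is bounded on $A$-adequate hyperbolic links of bounded volume.

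In this paper we prove a linear lower bound with no further hypothesis on the diagram. The terms in the statement are defined in Section~\ref{Sec:States}.

\begin{theorem}\label{Thm:Intro}
There is a universal constant $C>0$ such that the following hold for every hyperbolic link $L$ in $S^3$.
\begin{enumerate}
\item If $L$ is $A$-adequate, then
\[ \vol(S^3\setminus L)\geq \beta_A(L)/C. \]
The same holds with $B$ in place of $A$.
\item More generally, if a diagram of $L$ has an adequate homogeneous state $\sigma$, with reduced state graph $G'_\sigma$, then $\vol(S^3\setminus L)\geq b_1(G'_\sigma)/C$.
\item If $L$ is adequate, with $m$ components and Turaev genus $g$, then
\[ \frac{\beta_A(L)+\beta_B(L)}{2C}\leq \vol(S^3\setminus L)\leq 60\,v_3\bigl(\beta_A(L)+\beta_B(L)+4g+m-1\bigr), \]
where $v_3$ is the volume of a regular ideal tetrahedron.
\end{enumerate}
\end{theorem}

Theorem~\ref{Thm:Intro} is a consequence of Theorems~\ref{Thm:Coefficient}, \ref{Thm:StateRank}, \ref{Thm:RankVolume}, and~\ref{Thm:Upper}. The constant $C$ comes from triangulating the thick part of a hyperbolic manifold. We do not compute it, and we do not decide whether \eqref{Eqn:FKP} holds with $\|E_c\|$ simply deleted.

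Our starting point is the method of angled chunks of Howie and Purcell \cite{hp20}. They cut a link exterior along a checkerboard surface and then into pieces that need not be balls. Combinatorial area is additive over the pieces, and it is non-negative once the disks meeting few edges are under control. Surfaces of area zero are then rigid enough to be read from the diagram.

We apply this principle twice: first to a checkerboard surface, and then with the exteriors of Murasugi summands as the pieces. We do not try to list the surfaces of area zero. We record only their homology classes, and show that these span a subspace of codimension at least $\beta_A(L)$. A normal surface argument bounds the same codimension linearly in the volume. Unlike the Euler characteristic of the guts, this codimension is able to detect solid tori in the complement of the surface.

\subsection{Organisation of results}
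Section~\ref{Sec:States} reviews states and their surfaces. In Section~\ref{Sec:Area} we define the subspace spanned by surfaces of area zero. We study it for checkerboard surfaces in Section~\ref{Sec:Checkerboard}, and for Murasugi sums in Section~\ref{Sec:Murasugi}. The volume estimates are proved in Section~\ref{Sec:Volume}.

\subsection{Sources of the argument}
The analysis of squares in Section~\ref{Sec:Checkerboard} descends from Lackenby \cite{lac04}; compare \cite[Section~6]{hp20}. Cutting along the disk complementary to a Murasugi polygon is an idea of Gabai \cite{gab83}, extended to non-orientable surfaces by Ozawa \cite{oza11} and refined by Kindred \cite{kin24}. For Seifert surfaces, our area is the complexity underlying the generalised Thurston norm \cite{sch89}, whose relation to product regions is familiar from sutured manifold theory \cite{juh10, az22}. The count in Section~\ref{Sec:Lower} is of the type used by Kneser and Haken. Turaev surfaces were used to compare twist number with Jones coefficients in \cite{fkp08}, for highly twisted diagrams.

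\section{States and their surfaces}\label{Sec:States}

All diagrams are connected diagrams on $S^2$. This is no restriction for hyperbolic links. Homology has rational coefficients until Section~\ref{Sec:Upper}.

\begin{definition}
A \emph{state} $\sigma$ of a diagram is a choice of the $A$- or $B$-smoothing at each crossing. The smoothed diagram is a union of \emph{state circles}. The \emph{state graph} $G_\sigma$ has a vertex for each state circle and an edge for each crossing, labelled $A$ or $B$. The \emph{reduced graph} $G'$ of a graph $G$ is obtained by identifying edges with the same endpoints.

The state is \emph{adequate} if $G_\sigma$ has no loops. It is \emph{homogeneous} if the edges in each block of $G_\sigma$ have a common label, where a \emph{block} is a maximal connected subgraph with no cut vertex.

A diagram is \emph{$A$-adequate} if its all-$A$ state is adequate, and similarly for $B$. It is \emph{semi-adequate} if one of these holds, and \emph{adequate} if both do. A link has one of these properties if one of its diagrams does.
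\end{definition}

The all-$A$ and all-$B$ states are homogeneous. We write $G_A$ and $G_B$ for their graphs. For an $A$-adequate diagram, the all-$A$ state produces one of the two extreme terms of the Jones polynomial. Let $\beta_A(L)$ be the absolute value of the coefficient of the adjacent power of $t$, and define $\beta_B(L)$ likewise.

\begin{theorem}[Dasbach--Lin \cite{dl06}, Stoimenow \cite{sto11}]\label{Thm:Coefficient}
For a connected $A$-adequate diagram of $L$, we have $\beta_A(L)=b_1(G'_A)$. The same holds with $B$ in place of $A$.
\end{theorem}

The \emph{state surface} $S_\sigma$ is formed by capping the state circles with disjoint disks below the projection sphere, and attaching a half-twisted band at each crossing. It spans the link and has $G_\sigma$ as a spine. For a connected plane graph $G$, let $S(G)$ be the surface with a disk at each vertex and a half-twisted band along each edge, all twists having the same handedness. This is a checkerboard surface of an alternating diagram. Either handedness is allowed.

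\begin{definition}\label{Def:Murasugi}
Let a 2-sphere split $S^3$ into balls $B_1$ and $B_2$. Let $S_i\subset B_i$ be connected spanning surfaces of links, each meeting the sphere in the same $2n$-gon $P$, where $n\geq1$. Suppose the sides of $P$ are alternately of \emph{type 1} and \emph{type 2}, where a side of type $i$ is properly embedded in $S_i$ and lies in the boundary of the other surface. Then $S=S_1\cup S_2$ is a \emph{Murasugi sum} of $S_1$ and $S_2$.
\end{definition}

No orientations are involved here. Note that $H_1(S)=H_1(S_1)\oplus H_1(S_2)$.

\begin{proposition}[Cromwell \cite{cro89}, Ozawa \cite{oza11}]\label{Prop:Blocks}
Let $\sigma$ be an adequate homogeneous state, and let $G_1,\dots,G_k$ be the blocks of $G_\sigma$. Then the $G_j$ are plane graphs, and $S_\sigma$ is an iterated Murasugi sum of the surfaces $S(G_j)$.
\end{proposition}

The sums are taken along the disks corresponding to cut vertices. Cromwell treats the Seifert state and Ozawa the general case.

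\section{Combinatorial area and flat surfaces}\label{Sec:Area}

Let $S$ be a connected spanning surface for a link $L$, not necessarily orientable. Let $N(S)$ be a closed regular neighbourhood of $S$ in $S^3$, and let $X_S$ be the closure of its complement. Push $L$ outwards onto $\bdy N(S)=\bdy X_S$. Then $R_S=\bdy X_S\setminus L$ double covers the interior of $S$. A neighbourhood of $L$ in $\bdy X_S$ is the parabolic locus of \cite{hp20}.

By a \emph{surface in $X_S$} we mean a compact, oriented, properly embedded surface whose boundary is transverse to $L$.

\begin{definition}
The \emph{combinatorial area} of a surface $F$ in $X_S$ is
\[ a(F)=\pi\,|\bdy F\cap L|-2\pi\chi(F). \]
The \emph{class} $[F]$ is the class of $\bdy F$ in $H_1(N(S))=H_1(S)$.
\end{definition}

This is the value that the Gauss--Bonnet formula of \cite[Section~3]{hp20} assigns to a normal surface in a bounded angled chunk decomposition. A connected surface with non-empty boundary has negative area exactly when it is a disk meeting $L$ at most once.

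\begin{definition}
A disk in $X_S$ is \emph{bad} if it meets $L$ exactly once, or if it misses $L$ and its boundary bounds no disk in $R_S$. The surface $S$ is \emph{essential} if $X_S$ contains no bad disk.

A surface in $X_S$ is \emph{flat} if it is a disk meeting $L$ twice or an annulus missing $L$. Let $Z(S)\subset H_1(S)$ be the subspace spanned by the classes of flat surfaces, and set
\[ \rho(S)=\dim H_1(S)/Z(S). \]
\end{definition}

The flat surfaces are precisely the connected surfaces of area zero with non-empty boundary. We need a weak normal form for them, and for bad disks.

\begin{definition}
Let $\W$ be a finite union of disjoint disks in $X_S$, each meeting $L$. A \emph{side} of $\W$ is a component of $\bdy\W\setminus L$. A surface $F$ in general position with respect to $\W$ is \emph{tight} if:
\begin{enumerate}
\item[(T1)] $F\cap\W$ contains no closed curve;
\item[(T2)] no arc of $F\cap\W$ has both endpoints on one side;
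\item[(T3)] no disk in $R_S$ with interior disjoint from $\bdy\W$ is bounded by an arc of $\bdy F$ and an arc of a side.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Tight}
Fix $\W$ as above.
\begin{enumerate}
\item If $S$ is not essential, then there is a tight bad disk.
\item If $S$ is essential and $F$ is flat with $[F]\neq0$, then there is a tight flat surface with the same class.
\end{enumerate}
\end{lemma}

\begin{proof}
Among bad disks, or among flat surfaces in the given class, choose $F$ to minimise $(|\bdy F\cap\bdy\W|,\,|F\cap\W|)$ lexicographically. If (T3) fails, an isotopy pushing the disk across the side lowers the first entry. If (T1) fails, compress $F$ along an innermost disk of $\W$. If (T1) holds and (T2) fails, boundary compress $F$ along an outermost disk of $\W$ meeting just one side.

Neither surgery changes the class or the number of intersections with $L$, and every component of the result has lower complexity than $F$. So it suffices to find a component of the same kind as $F$.

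Suppose $F$ is a bad disk. A compression leaves a disk with the same boundary. A boundary compression gives two disks. If $F$ meets $L$ once, so does one of them. If $F$ misses $L$, then $\bdy F$ is a band sum in $R_S$ of their boundaries, so these cannot both bound disks in $R_S$. In each case some component is bad.

Suppose $S$ is essential and $F$ is flat. After either surgery at most one component is flat, and the others are spheres or disks meeting $L$ at most once. These others have class zero, since $S$ is essential. As $[F]\neq0$, there is a flat component with class $[F]$.
\end{proof}

\section{Checkerboard surfaces}\label{Sec:Checkerboard}

In this section we treat a single block.

\begin{proposition}\label{Prop:Checkerboard}
Let $G$ be a connected plane graph with no loops and no cut vertices. Then $S=S(G)$ is essential, and $Z(S)$ lies in the kernel of the natural surjection $H_1(S)=H_1(G)\to H_1(G')$.
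\end{proposition}

If $G$ has at most one edge, then $S$ is a disk and the result is immediate. So assume $G$ has at least two edges. Then each face $f$ of $G$ is bounded by an embedded cycle $\bdy f$.

\subsection{The decomposition}
We use the checkerboard decomposition of $X_S$, as in \cite[Section~3]{hp20}, in the following form. Take $N(S)$ to be a regular neighbourhood of $G$. The projection sphere meets $X_S$ in a union $\W$ of white disks $W_f$, one for each face $f$, and these cut $X_S$ into two balls $B^+$ and $B^-$.

Each of the surfaces $\bdy X_S\cap B^\pm$ is a copy of a planar neighbourhood of $G$. The link crosses it in one arc for each edge of $G$, cutting it into shaded disks $A^\pm_u$, one for each vertex $u$. The link meets $\bdy W_f$ once at each corner of $f$, so the sides of $W_f$ correspond to the edges of $\bdy f$.

All bands have the same handedness. Hence we may orient the sphere, and with it each cycle $\bdy f$, so that:
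\begin{equation}\label{Eqn:Rotation}
\text{if an edge of $\bdy f$ runs from $u$ to $u'$, that side of $W_f$ borders $A^+_u$ and $A^-_{u'}$.}
\end{equation}
This is the familiar rotation by one notch in the gluing of white faces.

A closed curve in general position on $\bdy X_S$ determines a closed walk in $G$, which represents its class in $H_1(S)$. The walk stays at $u$ while the curve is in $A^\pm_u$. It traverses an edge whenever the curve crosses an arc of $L$ or a side of $\W$ belonging to that edge.

Let $F$ be tight, and call the components of $F\cap B^\pm$ its \emph{pieces}. A \emph{passage} of a piece $Q$ is an arc of $\bdy Q\cap\W$ or a point of $\bdy Q\cap L$. When all angles are $\pi/2$, each passage contributes $\pi$ to the area. Explicitly, let $k(Q)$ be the number of passages. Cutting along an arc raises the Euler characteristic by one and creates two passages, so
\begin{equation}\label{Eqn:GB}
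a(F)=\sum_Q\bigl(\pi k(Q)-2\pi\chi(Q)\bigr).
\end{equation}

\begin{lemma}\label{Lem:Squares}
Let $F$ be a connected tight surface with $a(F)\leq0$ whose boundary meets $L\cup\bdy\W$. Then $a(F)=0$, and each piece is a disk with exactly two passages. The two passages join the same pair of distinct vertices of $G$, and they do not lie in the same white disk.
\end{lemma}

\begin{proof}
Every piece has a passage, by (T1) and the connectedness of $F$. Each passage joins shaded disks belonging to distinct vertices. For a point of $L$, this holds because $G$ has no loops. For an arc in $W_f$, the endpoints lie on distinct sides by (T2), and these border distinct shaded disks of the ball because $\bdy f$ is embedded.

Thus $k(Q)\geq2$ for every piece, and every term of \eqref{Eqn:GB} is non-negative. So all terms vanish, and each piece is a disk with two passages. If both passages lay in $W_f$, an arc of $\bdy Q$ in a shaded disk would have both endpoints on one side of $W_f$. This would contradict (T3).
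\end{proof}

\subsection{Chains of squares}

\begin{proof}[Proof of Proposition~\ref{Prop:Checkerboard}]
A curve on $\bdy X_S$ missing $L\cup\bdy\W$ lies in a shaded disk, and so bounds a disk in $R_S$. By Lemma~\ref{Lem:Squares}, there is therefore no tight bad disk. By Lemma~\ref{Lem:Tight}, $S$ is essential.

Now let $F$ be flat with $[F]\neq0$. We may assume $F$ is tight. By Lemma~\ref{Lem:Squares}, it is a chain of squares $Q_i$, lying alternately in $B^+$ and $B^-$. If $F$ is a disk, the chain is a row $Q_0,\dots,Q_n$ with a point of $L$ at each end. If $F$ is an annulus, the chain is cyclic.

Let $u_i\neq v_i$ be the two vertices visited by $Q_i$, labelled so that the $u_i$ occur along one edge of the chain and the $v_i$ along the other. By \emph{step $i$} we mean the move from $Q_i$ to $Q_{i+1}$. It takes place in some face $f$. By \eqref{Eqn:Rotation}, it moves both vertices one place forwards along $\bdy f$ if $Q_i\subset B^+$, and one place backwards if $Q_i\subset B^-$.

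Write $[uv]$ for the oriented edge of $G'$ from $u$ to $v$. Up to sign, the image of $[F]$ in $H_1(G')$ is
\begin{equation}\label{Eqn:Class}
\sum_i\bigl([u_iu_{i+1}]-[v_iv_{i+1}]\bigr)+[u_nv_n]-[u_0v_0],
\end{equation}
where the last two terms are omitted for an annulus.

Call step $i$ \emph{short} if $u_{i+1}=v_i$ or $v_{i+1}=u_i$. In either case, substitution gives
\[ [u_iu_{i+1}]-[v_iv_{i+1}]=[u_iv_i]-[u_{i+1}v_{i+1}]. \]
So if every step is short, \eqref{Eqn:Class} telescopes to zero.

Suppose instead that step $i$, in the face $f$, is not short. Then $u_i,u_{i+1},v_i,v_{i+1}$ are distinct, and the pairs $\{u_i,v_i\}$ and $\{u_{i+1},v_{i+1}\}$ interleave on $\bdy f$. The other passage of $Q_i$ gives an arc in $S^2$ from $u_i$ to $v_i$. This arc either crosses a face other than $f$, or is an edge of $G$. In the second case it is not an edge of $\bdy f$, since its endpoints are not neighbours on that cycle. Similarly, $Q_{i+1}$ gives an arc from $u_{i+1}$ to $v_{i+1}$.

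Both arcs lie in the disk complementary to $f$, so they must cross, however they are drawn within their faces. Hence they lie in a common face $f'\neq f$, and the two pairs interleave on $\bdy f'$ as well. It follows that steps $i-1$ and $i+1$ exist, that both take place in $f'$, and that neither is short.

Repeating the argument, we find that $F$ is an annulus and that its steps alternate between $f$ and $f'$. In particular, all the $u_j$ and $v_j$ lie on both $\bdy f$ and $\bdy f'$. List the common vertices of these cycles as $w_1,\dots,w_r$, in their cyclic order on $\bdy f$. They occur in the opposite order on $\bdy f'$, as one sees by joining each of them to a point of $f$ and to a point of $f'$.

After reversing the chain if necessary, steps in $f$ move forwards along $\bdy f$ and steps in $f'$ move backwards along $\bdy f'$. So every step moves each of the two vertices from some $w_l$ to $w_{l+1}$. The closed walks $(u_j)$ and $(v_j)$ thus run around the same cycle of $G'$, in the same direction, for the same number of steps. Again \eqref{Eqn:Class} is zero.
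\end{proof}

\section{Murasugi sums}\label{Sec:Murasugi}

We now pass from blocks to state surfaces. The main result of this section is the following. The fact that $S_\sigma$ is essential is due to Ozawa \cite{oza11}; it falls out of the same argument.

\begin{theorem}\label{Thm:StateRank}
If $\sigma$ is an adequate homogeneous state of a connected diagram, then $S_\sigma$ is essential and $\rho(S_\sigma)\geq b_1(G'_\sigma)$.
\end{theorem}

Let $S$ be a Murasugi sum of $S_1$ and $S_2$, with notation as in Definition~\ref{Def:Murasugi}. Choose $N(S)$ to meet the summing sphere in a disk slightly larger than $P$. The complementary disk $\Delta$ is properly embedded in $X_S$. It meets $L$ in $2n$ points, and its sides inherit types from the sides of $P$.

The disk $\Delta$ cuts $X_S$ into $X_1=X_S\cap B_1$ and $X_2=X_S\cap B_2$. The union $(N(S)\cap B_1)\cup B_2$ is a regular neighbourhood of $S_1$, so we may identify $X_1$ with $X_{S_1}$. Under this identification $\Delta$ is the copy of $P$ that faces $B_2$, and the link $L_1=\bdy S_1$ is the union of $L\cap B_1$ with the type 2 sides of $\Delta$. The type 1 sides are properly embedded arcs in $R_{S_1}$. The same holds with the indices exchanged.

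Thus each side of $\Delta$ contributes exterior angle $\pi$ to one of the two pieces and $0$ to the other. These values replace the right angles of Section~\ref{Sec:Checkerboard}. They have the same sum, so area is again additive.

\begin{lemma}\label{Lem:Additive}
Let $F$ be a surface in $X_S$ that is tight with respect to $\Delta$, and let $F_i=F\cap X_i$, regarded as a surface in $X_{S_i}$. Then
\[ a(F)=a(F_1)+a(F_2) \quad\text{and}\quad [F]=[F_1]+[F_2]. \]
\end{lemma}

\begin{proof}
Suppose $F\cap\Delta$ consists of $s$ arcs. Then $\chi(F_1)+\chi(F_2)=\chi(F)+s$. Each of the $2s$ endpoints lies on exactly one of $L_1$ and $L_2$, so
\[ |\bdy F_1\cap L_1|+|\bdy F_2\cap L_2|=|\bdy F\cap L|+2s. \]
This gives the first equation.

The projection $H_1(S)\to H_1(S_1)$ is induced by the inclusion of $N(S)$ in $(N(S)\cap B_1)\cup B_2$. The cycles $\bdy F$ and $\bdy F_1$ differ by a cycle in the ball $B_2$, so $[F]$ projects to $[F_1]$. Likewise it projects to $[F_2]$ in $H_1(S_2)$.
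\end{proof}

\begin{lemma}\label{Lem:Nonnegative}
Suppose $S_1$ and $S_2$ are essential. If $F$ is connected, tight, and meets $\Delta$, then every component of $F_1$ and of $F_2$ has non-negative area.
\end{lemma}

\begin{proof}
Let $Q$ be a component of $F_1$, say. Its boundary contains an arc of $F\cap\Delta$. If $a(Q)<0$, then $Q$ is a disk meeting $L_1$ at most once. Since $S_1$ is essential, $\bdy Q$ misses $L_1$ and bounds a disk $E\subset R_{S_1}$.

The curve $\bdy Q$ crosses $\bdy\Delta$, and does so only in type 1 sides. These sides end on $L_1$, so they meet $E$ in a non-empty collection of properly embedded arcs. An outermost one cuts off a disk $E'\subset E$, bounded by an arc of a side and an arc of $\bdy Q$, with interior disjoint from $\bdy\Delta$. If $E'\subset\Delta$, then (T2) fails. Otherwise $E'\subset R_S$, and (T3) fails.
\end{proof}

\begin{proposition}\label{Prop:Murasugi}
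If $S_1$ and $S_2$ are essential, then $S$ is essential, and
\[ Z(S)\subset Z(S_1)\oplus Z(S_2). \]
In particular, $\rho(S)\geq\rho(S_1)+\rho(S_2)$.
\end{proposition}

\begin{proof}
If $S$ is not essential, Lemma~\ref{Lem:Tight} gives a tight bad disk $F$. It has negative area, so by Lemmas~\ref{Lem:Additive} and~\ref{Lem:Nonnegative} it misses $\Delta$. Say $F\subset X_1$. As $S_1$ is essential, $\bdy F$ misses $L_1$ and bounds a disk $E\subset R_{S_1}$. The curve $\bdy\Delta$ is disjoint from $\bdy E$ and meets $L_1$, so it is disjoint from $E$. Hence $E\subset R_S$, contradicting the assumption that $F$ is bad.

Now let $F$ be flat with $[F]\neq0$. By Lemma~\ref{Lem:Tight}, we may take it to be tight. If it misses $\Delta$, then it is a flat surface in one of the $X_{S_i}$. Otherwise the components of $F_1$ and $F_2$ have non-empty boundary, and they have non-negative areas summing to zero. So they are all flat. In either case, $[F]=[F_1]+[F_2]$ lies in $Z(S_1)\oplus Z(S_2)$.
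\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:StateRank}]
Let $G_1,\dots,G_k$ be the blocks of $G_\sigma$. By Proposition~\ref{Prop:Checkerboard}, each $S(G_j)$ is essential, with $\rho(S(G_j))\geq b_1(G'_j)$. Propositions~\ref{Prop:Blocks} and~\ref{Prop:Murasugi} show by induction that $S_\sigma$ is essential, with $\rho(S_\sigma)\geq\sum_j b_1(G'_j)$. Edges with the same endpoints lie in the same block, so this sum is $b_1(G'_\sigma)$.
\end{proof}

\section{Bounds on volume}\label{Sec:Volume}

\subsection{The lower bound}\label{Sec:Lower}
We use the following theorem, of which a detailed proof is given by Kobayashi and Rieck \cite{kr11}.

\begin{theorem}[J{\o}rgensen, Thurston]\label{Thm:JT}
There is a universal constant $C_0$ with the following property. Let $M$ be a compact orientable 3-manifold whose interior is hyperbolic of finite volume. Then there is a possibly empty collection of disjoint solid tori $V_1,\dots,V_k$ in $M$, whose cores are closed geodesics, such that the closure $M_0$ of $M\setminus\bigcup V_j$ has a triangulation with at most $C_0\vol(M)$ tetrahedra.
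\end{theorem}

\begin{theorem}\label{Thm:RankVolume}
Let $S$ be a connected essential spanning surface for a hyperbolic link $L$. Then
\[ \rho(S)\leq 18\,C_0\vol(S^3\setminus L). \]
\end{theorem}

\begin{proof}
Let $M$ be the exterior of $L$. Take $M_0$ as in Theorem~\ref{Thm:JT}, triangulated with $t$ tetrahedra. We show that $\rho(S)\leq18t$. If $\chi(S)\geq0$ then $\rho(S)\leq1$, so assume $\chi(S)<0$.

\emph{Normal form.} Let $\Sigma$ be the frontier of a regular neighbourhood of $S\cap M$ in $M$. It is two-sided, and it cuts $M$ into an $I$-bundle over $S$ and a copy $X$ of $X_S$. The part of $\bdy X$ on $\bdy M$ is a union of annuli, whose cores we identify with $L$. Since $S$ is essential, $\Sigma$ is incompressible.

Isotope $\Sigma$ to meet $\bigcup V_j$ in meridian disks, as few as possible. Then $\Sigma_0=\Sigma\cap M_0$ is incompressible in $M_0$. Indeed, the boundary of a compressing disk would bound a disk in $\Sigma$ containing some of the meridian disks, and these could be removed by an isotopy because $M$ is irreducible.

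The manifold $M_0$ is irreducible, since no ball in $M$ contains a closed geodesic. Its boundary consists of tori and it is not a solid torus, so it is also boundary irreducible. Every component of $\Sigma_0$ has negative Euler characteristic. As $\bdy M_0$ consists of tori, it follows that $\Sigma_0$ is boundary incompressible as well. By Haken's theorem \cite{hak61}, we may isotope $\Sigma_0$ to be normal with respect to the triangulation. Extend this isotopy over the $V_j$.

\emph{Counting cells.} Normal arcs cut each triangle into \emph{rectangles}, lying between parallel arcs, and at most four other regions. A rectangle has two horizontal sides on $\Sigma$ and two vertical sides on edges of the triangulation.

Let $K_1\subset X$ be the union of $\bdy X$, the segments of edges lying in $X$, and the rectangles lying in $X$. Form $K_2$ from $K_1$ by attaching the remaining regions of triangles that lie in $X$, and then one meridian disk for each $V_j$ contained in $X$. There are at most $4t$ triangles, and each $\bdy V_j$ contains at least two of them. So at most $16t+2t$ two-cells are attached, and $\dim H_2(K_2,K_1)\leq18t$.

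The complement of $K_2$ in $X$ is a union of open balls. They are the parts of tetrahedra and of the $V_j$ that are cut off by disks. Hence $H_2(K_2,\bdy X)\to H_2(X,\bdy X)$ is onto. Consequently, the image of $H_2(K_1,\bdy X)$ has codimension at most $18t$ in $H_2(X,\bdy X)$.

By excision and the exact sequence of the pair $(S^3,N(S))$, taking boundaries gives an isomorphism
\[ H_2(X,\bdy X)\cong H_2(S^3,N(S))\cong H_1(S). \]
It carries the relative class of a surface $F$ to $[F]$. So it remains to show that the image of $H_2(K_1,\bdy X)$ is carried into $Z(S)$.

\emph{Cycles made of rectangles.} The space $H_2(K_1,\bdy X)$ is spanned by integer combinations of oriented rectangles whose vertical sides cancel in the interior of $X$. Given such a combination, replace each rectangle by the corresponding number of parallel oriented copies.

Around an edge segment in the interior of $X$, equally many sheets are then co-oriented in each rotational direction. Join two adjacent sheets of opposite direction, push them off the segment, and repeat. Separate the sheets that end on a common segment of $\bdy M$. We obtain an embedded oriented surface in the same class, each component of which is a chain of rectangles glued along vertical sides.

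A closed chain is an annulus with boundary on $\Sigma$, and so it is flat. An open chain is a disk that meets $\bdy M$ in two arcs. After an isotopy, each arc crosses the core of its annulus at most once. The disk is then flat, or else it meets $L$ at most once and has class zero because $S$ is essential. In all cases the class lies in $Z(S)$.
\end{proof}

The following example shows that hyperbolicity is needed, and that volume cannot be replaced by simplicial volume.

\begin{example}
The connected sum of $k$ trefoils of suitable handedness has an alternating diagram for which $G_A$ is a union of $k$ triangles joined at cut vertices. The 2-parallel of this diagram is prime and $A$-adequate, and its reduced all-$A$ graph is obtained from $G_A$ by attaching pendant edges. Thus $\beta_A=k$ for both links. However, both exteriors are graph manifolds, and have simplicial volume zero.
\end{example}

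\subsection{The upper bound}\label{Sec:Upper}
Homology now has coefficients in $\mathbb{F}_2$. Let $D$ be an adequate diagram, with $c$ crossings, of a hyperbolic link $L$ with $m$ components. Then $D$ is prime, since an adequate diagram with crossings represents a non-trivial link \cite{lt88}. Let $v_A$ and $v_B$ be the numbers of vertices of $G_A$ and $G_B$.

The \emph{Turaev surface} $T$ of $D$ is a closed orientable surface of genus
\[ g=(2+c-v_A-v_B)/2. \]
The link has an alternating diagram on $T$ with the same crossings, and its two checkerboard graphs are $G_A$ and $G_B$. These are dual graphs, cellularly embedded in $T$ \cite{dfk08}. Since $D$ is adequate, $g$ is the Turaev genus of $L$ \cite{abe09}.

Call two crossings \emph{twist equivalent} if some simple closed curve in $S^2$ meets $D$ only at these crossings, passing between opposite corners at each. Let $\tw(D)$ be the number of classes of the equivalence relation this generates. Flypes gather each class into a single twist region; see \cite{fkp09}. So the upper bound of Lackenby, Agol, and D.~Thurston \cite{lac04} gives
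\begin{equation}\label{Eqn:AT}
\vol(S^3\setminus L)\leq10\,v_3\,(\tw(D)-1).
\end{equation}

\begin{theorem}\label{Thm:Upper}
With this notation, $\tw(D)\leq6\bigl(\beta_A(L)+\beta_B(L)+4g+m-1\bigr)$.
\end{theorem}

An \emph{$A$-family} is the set of crossings identified to one edge of $G'_A$, and similarly for $B$. Let $e_A$ and $e_B$ be the numbers of families, and put $\beta=\beta_A(L)+\beta_B(L)$. By Theorem~\ref{Thm:Coefficient},
\begin{equation}\label{Eqn:Beta}
\beta=e_A+e_B-c+2g.
\end{equation}

\begin{lemma}\label{Lem:Cover}
There is a collection of at most $\beta+2g+m-1$ families that together contain every crossing.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the bipartite multigraph whose vertices are the families, with one edge for each crossing, joining the two families that contain it. Let $r$ be the rank over $\mathbb{F}_2$ of its $e_A\times e_B$ adjacency matrix.

Regard sets of crossings as vectors in $\mathbb{F}_2^c$. Let $U_A$ be the space of sets meeting each $A$-family evenly, and define $U_B$ similarly. Elements of $U_A$ are cycles of $G_A$, and elements of $U_B$ are cycles of $G_B$. Write $[x]_A$ and $[x]_B$ for the corresponding classes in $H_1(T)$. As the graphs are dual, the dot product of a cycle of $G_A$ with a cycle of $G_B$ is their intersection number on $T$.

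The dot product on $U_A\times U_B$ therefore has rank at most $2g$. The space $U_B^\perp$ consists of the unions of $B$-families, so $U_A\cap U_B^\perp$ is the kernel of the adjacency matrix and has dimension $e_B-r$. Hence $(c-e_A)-(e_B-r)\leq2g$. By \eqref{Eqn:Beta}, this says that $r\leq\beta$.

Next, $U_A\cap U_B$ is the cycle space of $\Gamma$. Adding a half twist to every band of a neighbourhood of $G_A$ in $T$ produces a checkerboard surface for $L$, which has $m$ boundary components. The intersection form of this surface is $\langle x,y\rangle=[x]_A\cdot[y]_A+x\cdot y$, and its radical has dimension $m-1$. For $x\in U_A\cap U_B$ and any cycle $y$ of $G_A$, we have
\[ \langle x,y\rangle=\bigl([x]_A+[x]_B\bigr)\cdot[y]_A. \]
So the kernel of the map $x\mapsto[x]_A+[x]_B$ on $U_A\cap U_B$ lies in the radical. It follows that $b_1(\Gamma)\leq2g+m-1$.

Finally, take a maximum matching in $\Gamma$, with $\nu$ edges, and extend it to a maximal forest. A forest has at most one perfect matching. So in the adjacency matrix of the forest, the minor on the matched vertices is non-zero. Restoring each of the other $b_1(\Gamma)$ edges changes the rank by at most one. Thus
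\[ \nu\leq r+b_1(\Gamma)\leq\beta+2g+m-1. \]
By K\"onig's theorem, some $\nu$ vertices of $\Gamma$ meet every edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Upper}]
Two crossings in the same $A$-family form a cycle of length two in $G_A\subset T$. Call them \emph{homologous} if this cycle is zero in $H_1(T)$. This is an equivalence relation on each family.

Homologous crossings are twist equivalent. For their cycle separates $T$, so smoothing both crossings along it disconnects the diagram. This is a property of the underlying abstract graph, and so it holds for $D$ in $S^2$ too. Since neither crossing is nugatory, a curve separating the two parts can be drawn to meet $D$ at exactly these two crossings.

Suppose the collection in Lemma~\ref{Lem:Cover} contains $k_A$ of the $A$-families and $k_B$ of the $B$-families. Choose one edge from each class of homologous crossings in these $A$-families. The chosen edges form a graph in $T$ with at most $2k_A$ vertices, with no loops, and in which no two edges bound a disk. Unless there is only one edge, each complementary disk region has at least three sides. By Euler's formula, the graph has at most $6k_A+6g$ edges. The $B$-families likewise give at most $6k_B+6g$ edges.

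Every crossing is twist equivalent to a chosen one. Therefore
\[ \tw(D)\leq6(k_A+k_B)+12g\leq6(\beta+4g+m-1).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Intro}]
Take $C=18C_0$. Item (2) follows by applying Theorem~\ref{Thm:RankVolume} to the surface $S_\sigma$ of Theorem~\ref{Thm:StateRank}. Item (1) is the case of the all-$A$ or all-$B$ state, by Theorem~\ref{Thm:Coefficient}. Averaging these two inequalities gives the lower bound in (3). The upper bound follows from \eqref{Eqn:AT} and Theorem~\ref{Thm:Upper}.
\end{proof}

\end{document}
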